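# The impulsive load problem of gas dynamics: global regularity and convergence to the self-similar solution of the second kind

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cold gas filling a half-space is struck by a short pressure pulse and then left open to vacuum. Since the 1950s the flow has been expected to approach a self-similar solution whose exponent is not fixed by dimensional analysis. We prove that the flow behind the shock stays regular for all time if and only if the adiabatic exponent satisfies $\gamma\ge2$. For every $\gamma\ge5/3$, and for $\gamma=7/5$, we prove that the shock and its domain of dependence exist for all time and converge to a self-similar solution at a power rate. For $\gamma=7/5$ this gives the classical law $t^{3/5}$. The problem has no small parameter.

## 1. The problem and the result

Let $m>0$ be the mass coordinate, $v$ the specific volume, $u$ the velocity and $p$ the pressure. The Euler equations are
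$$v_t=u_m,\qquad u_t+p_m=0,\qquad \Big(\frac{pv}{\gamma-1}+\frac{u^2}2\Big)_t+(pu)_m=0. \tag{1}$$
Initially $(v,u,p)=(1,0,0)$. A constant pressure $p_0$ acts at $m=0$ for $-t_0<t<0$, and $p(0,t)=0$ for $t>0$. The load drives a shock $m=M(t)$, just behind which
$$v=v_s:=\frac{\gamma-1}{\gamma+1},\qquad u=\frac{2\dot M}{\gamma+1},\qquad p=\frac{2\dot M^2}{\gamma+1}. \tag{2}$$

Let $C=\sqrt{\gamma p/v}$ and $c=Cv$. The *forward* and *backward* characteristics are $dm/dt=\pm C$. We use the constants
$$\epsilon=\frac1{\gamma+1},\quad k=\frac{\gamma+1}{2\gamma},\quad h=\frac{2(\gamma-1)}{\gamma+1},\quad \theta=1+h,\quad \sigma=\sqrt{\frac{\gamma-1}{2\gamma}},$$
$$\lambda=\frac{(1-\sigma)(2\sigma-1)}{(1+\sigma)(1+2\sigma)},\qquad \chi=\frac{2(1-\sigma)}{1+2\sigma}.$$
They satisfy
$$\frac1k=1+\frac h2=2-2\epsilon,\qquad \frac{1-\lambda}\chi=h+\frac1k. \tag{3}$$
The sign of $\lambda$ is that of $\gamma-2$. On the shock, $\dot M=\sigma C$.

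At $t=0$ a centered rarefaction fan $C=m/t$ starts from the origin. Choose units so that $C=1$ in the uniform shocked state and the head of the fan meets the shock at the point $O$ where $m=t=1$. Let $c_0$ be the value of $c$ in that state. The flow is explicit except in the interaction region
$$t\ge1,\qquad 1/t\le m\le M(t).$$

A *regular solution* is a continuation of the explicit flow that satisfies (1) and (2), has $p,v>0$, is continuous behind the shock, and is smooth up to the boundary in each of the two parts into which $m=1$ divides this region.

Let $\Gamma$ be the forward characteristic from the origin on which $c/c_0=(1-\sigma)/2$ in the fan. Equivalently, $u+2c/(\gamma-1)=0$ on its initial segment.

**Theorem.**

**(a)** If $\gamma\ge2$, there is a unique regular solution for all time.

**(b)** If $1<\gamma<2$, the regular solution breaks down no later than $T_*=(1+h/|\lambda|)^{1/h}$. If it lasts until $T_*$, then $p_m\to+\infty$ along $mt=1$.

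**(c)** If $5/3\le\gamma<2$ or $\gamma=7/5$, the regular solution exists for all time, and is unique, between $\Gamma$ and the shock. These two curves never meet.

**(d)** If $\gamma\ge5/3$ or $\gamma=7/5$, there are $n\in(1/2,2/3)$ and $A,\varrho>0$ such that
$$M(t)=At^n\big(1+O(t^{-\varrho})\big),\qquad \dot M(t)=nAt^{n-1}\big(1+O(t^{-\varrho})\big).$$
Moreover, uniformly for $\xi$ in compact subsets of $(0,1]$,
$$\big(v,\;u/\dot M,\;p/\dot M^2\big)(\xi M(t),t)=(\mathsf v,\mathsf u,\mathsf p)(\xi)+O(t^{-\varrho}).$$
The limit is the profile of a self-similar solution of (1)–(2) that is smooth across its sonic line and has $\mathsf p(0+)=0$. For $\gamma=7/5$,
$$n=\tfrac35,\qquad \mathsf v=\tfrac16\xi^{-5/3},\qquad \mathsf u=\tfrac5{12}(3-\xi^{-2/3}),\qquad \mathsf p=\tfrac56\xi .$$

Two things are not proved. For $\gamma<5/3$ with $\gamma\ne7/5$ we obtain only (b). For $\gamma<2$ we do not construct a weak continuation past the secondary singularity, so (c) and (d) concern the classical solution in its domain of determinacy.

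### Previous results

The self-similar solution is due to von Weizsäcker [1], Häfele [2] and Zel'dovich [3]. It is explicit for $\gamma=7/5$ and is a textbook example of self-similarity of the second kind [4, Ch. XII], [5]. The evidence that the actual flow approaches it is formal and numerical; see [4, 5] and, for $\gamma=3$, the particle simulations [6, 7]. I know of no earlier proof of global existence or of convergence for this problem, for any $\gamma$.

The nearest rigorous results are the following.

- Global piecewise smooth piston flows are known for small perturbations of a uniform shock [8]. Hu, Li and Zhang [9] allow large velocity variation, but for isentropic flow with small upstream density and small piston acceleration.
- Cialdea [10] proved radial stability of another solution of the second kind, Guderley's converging shock. He treats small perturbations, using weighted estimates along characteristics and computer assistance.
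- With variable entropy, rarefactive data can produce shocks [11]. Regularity is known for certain shock-free expanding flows [12].

In our problem the shock has infinite Mach number, the entropy variation is unbounded, there is a vacuum, and the data are not close to the limiting profile.

### Method

The key idea comes from Lai's work [13] on steady supersonic flow in a divergent duct. Lai divides the characteristic derivatives of the pressure by the power of the sound speed that turns the entropy gradient into a transported coefficient. He then finds an invariant region that survives up to vacuum. This builds on the characteristic decompositions of [14]; related Riccati systems appear in [15, 16].

Our variables $x,y$ below are the unsteady analogue of Lai's, multiplied by a factor that makes the system autonomous. Here the entropy gradient is not small, and it is fed back from the shock. We control this feedback and then show that the invariant region contracts to a single profile.

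## 2. The characteristic decomposition

**Local theory.** We use the following standard facts [8, 17]. Consider a strictly hyperbolic quasilinear system with a noncharacteristic boundary, whose boundary conditions can be solved for the incoming variables. Continuous, piecewise smooth data that are compatible to order zero have a unique local continuous, piecewise smooth solution. Jumps of derivatives travel along characteristics. The solution continues as long as the state stays in a compact set where these hypotheses hold and its first derivatives stay bounded.

These facts apply here. Near the shock, take the particle displacement as space coordinate. Its $m$-derivative is $v-1\neq0$, and it vanishes on the shock, which becomes a fixed boundary. The boundary conditions are $v=v_s$ and $p=(\gamma+1)u^2/2$. They determine the incoming entropy wave and backward wave because $C+2\dot M\ne0$. No boundary condition is needed on the characteristic $\Gamma$.

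**Variables.** Entropy is constant on particle paths behind the shock. Hence
$$C=K(m)e^{-2\varphi},\qquad \varphi=-\tfrac k2\log(p/p_0),$$
with $K=1$ for $m\le1$. Define
$$z=\log\int_0^mK^{-1/2},\qquad \ell=\frac{dm}{dz}=K^{1/2}e^z,\qquad D_\pm=\ell\,(C^{-1}\partial_t\pm\partial_m),$$
$$x=D_-\varphi,\qquad y=D_+\varphi,\qquad E=\epsilon\omega=\frac{\ell K'}{2K},\qquad R=\frac{\gamma+1}4\log\frac v{v_s}.$$
Then $D_\pm z=\pm1$ and $\ell'=1+E$. Also
$$R=\varphi-\psi(z),\qquad \psi=\frac{\log K}{2\epsilon},\qquad \frac{d\psi}{dz}=\omega .$$
The function $\omega$ depends only on $m$ and vanishes for $m<1$.

**Lemma 1.** Behind the shock,
$$\begin{aligned}D_+x&=F:=x(1-x+\theta y)-Ey, &\quad D_+R&=y-\omega,\\ D_-y&=G:=y(\theta x-1-y)+Ex, &\quad D_-R&=x+\omega.\end{aligned} \tag{4}$$
On the shock, for $t\ge1$,
$$R=0,\qquad y=\lambda x,\qquad \omega=\chi x. \tag{5}$$
The functions $x,y$ are continuous on the closed interaction region, and $x=1$ on $mt=1$.

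*Proof.* The characteristic equations $D_\pm p\pm CD_\pm u=0$ read
$$D_+u=qy,\qquad D_-u=-qx,\qquad q=\frac{2p}{kC}=4\epsilon c. \tag{6}$$
We have $D_+\log q=-hy-2E$ and $D_-\log q=-hx+2E$. Moreover
$$[D_+,D_-]=J(D_++D_-),\qquad J=\partial_z\log(\ell/C)=1-E+y-x.$$
Applying the commutator to $\varphi$ and to $u$ gives
$$D_+x-D_-y=J(x+y),\qquad D_+x+D_-y=2hxy+(J+2E)(x-y).$$
These yield (4).

The vector field $(1+\sigma)D_++(1-\sigma)D_-$ is tangent to the shock, along which $dR=0$ and $dp=2\sigma C\,du$. Therefore
$$(1+\sigma)y+(1-\sigma)x=2\sigma\omega=2\sigma\big[(1-\sigma)x-(1+\sigma)y\big],$$
which is (5).

Across $m=1$, both $p_t$ and $p_m=-u_t$ are continuous. On $mt=1$ the derivative $x$ is tangential, and it equals $1$ in the fan. ∎

**Proof of (b).** By Lemma 1, $y(O)=\lambda<0$. Along $mt=1$ we have $x=1$, $E=0$ and $D_-=t\,d/dt$. So $t\dot y=y(h-y)$, and
$$\frac1y=\frac1h+\Big(\frac1\lambda-\frac1h\Big)t^{-h}.$$
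Thus $y\to-\infty$ as $t\uparrow T_*$. Since $\varphi_m=(y-x)/(2m)$ there, $p_m\to+\infty$. ∎

## 3. Invariant regions and global existence

From now on, $\mathcal D$ denotes the interaction region if $\gamma\ge2$, and its part on or to the right of $\Gamma$ if $\gamma<2$. Traced into the past, forward characteristics in $\mathcal D$ reach $mt=1$, and backward characteristics reach the shock. We write $f_\pm=\max(\pm f,0)$.

**Lemma 2.** Let $L>1$, $\eta=(1-\lambda_+)L$ and $\Omega=\chi L\le1$. Suppose that
$$\eta>1+h\Omega,\qquad (1-h)\eta+(\epsilon-h)_+\Omega<1. \tag{7}$$
Put $S=Le^{hR}$. As long as $x>0$ in $\mathcal D$,
$$R\ge0,\qquad 0\le\omega\le\Omega,\qquad x<S,\qquad y\le S-\eta .$$

*Proof.* By (5), $\omega\ge0$. Then $D_-R>0$, so $R\ge0$. Work up to the first time at which $x=S$ somewhere. Until then $\omega\le\Omega$, and $y\le S-\eta$ on the shock.

At a point where $y=S-\eta\ge0$, the expression $D_-(y-S)=G-hS(x+\omega)$ is affine in $x$. It is nonpositive at $x=0$. At $x=S$ it equals
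$$(S-\eta)(\eta-1)-h\eta S+(\epsilon-h)\omega S,$$
which is negative by (7). So it is negative for $0<x\le S$, and $y\le S-\eta$ persists.

A point where $x=S$ cannot lie on $mt=1$. At such a point
$$D_+(x-S)=S(1-S+h\omega)+y(S-E)\le S(1+h\Omega-\eta)<0.$$
This is impossible at a first contact. ∎

**Lemma 3.** If $\gamma\ge2$, then $x\ge1$, $y\ge0$ and $0\le\omega\le k$ in $\mathcal D$.

*Proof.* By (3), $\eta=(h+1/k)\Omega$. Since $\epsilon<h$, condition (7) holds for every $\Omega$ slightly larger than $k$. So, as long as $x>1/2$, we have $0\le\omega\le k$ and $E<1/2$.

The equation for $y$ has the source $Ex\ge0$ and boundary data $\lambda x\ge0$. Hence $y\ge0$. Then
$$D_+(x-1)=-x(x-1)+y(\theta x-E)$$
gives $x\ge1$, which closes the continuity argument. ∎

For $\gamma\ge2$ we henceforth set $x_*=1$, $y_*=0$ and $\Omega=k$.

For $\gamma<2$ the shock reflects a compression, and we need numerical constants. There are two cases.

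- **Case A:** $\gamma=7/5$. Here $h=\frac13$, $\epsilon=\frac5{12}$, $\chi=6-2\sqrt7$, $\lambda=3\sqrt7-8$ and $(1-\sigma)/2>0.311$.
- **Case B:** $5/3\le\gamma<2$. By monotonicity in $\sigma$, we have $\frac12\le h<\frac23$, $\frac13<\epsilon\le\frac38$, $\frac12<\chi<0.584$, $|\lambda|<0.0213$, $h\chi<\frac13$ and $(1-\sigma)/2>\frac14$.

| | $L$ | $x_*$ | $y_*$ | range of $\omega$ | $\beta$ | $R_0$ | $I_-$ | $I_+$ | $\zeta$ |
|---|---|---|---|---|---|---|---|---|---|
| A | 1.32 | 0.85 | 1/12 | [0.602, 0.936] | 0.13 | 0.65 | 0.036 | 0.036 | 0.299 |
| B | 1.5 | 0.94 | 0.032 | [0.47, 0.876] | 0.09 | 0.36 | 0.007 | 0.02 | 0.236 |

In both cases (7) holds and $|\lambda|L\le y_*$.

**Lemma 4.** In cases A and B, $x>x_*$ and $y\ge-3$ in $\mathcal D$. Where $m\ge1$, also $y\ge-y_*$.

*Proof.* Work up to the first time at which $x=x_*$ somewhere. By Lemma 2 and (5), $\omega$ lies in the tabulated range for $m>1$, and $y\ge-y_*$ on the shock.

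*Step 1: the region $m\ge1$.* Along backward characteristics, $dy/dR=G/(x+\omega)$. For $-y_*\le y\le0$, the quantity
$$G-\beta(x+\omega)=x(\epsilon\omega+\theta y-\beta)-y(1+y)-\beta\omega$$
increases in each of $x,y,\omega$. At their least values it exceeds $0.006$ in case A and $0.001$ in case B. Thus
$$G\ge\beta(x+\omega)\qquad\text{for }-y_*\le y\le0. \tag{8}$$
It follows that $y\ge\min(0,\beta R-y_*)$. In particular $y\ge0$ for $R\ge R_0$.

For $R\le R_0$, Lemma 2 gives $x\le1.64$ in case A and $x\le1.91$ in case B. Hence
$$\frac{dy}{dR}\le\frac{\epsilon\omega x}{x+\omega}+\frac{\theta x-1}{x+\omega}\,y_+\le\frac14+y_+ .$$
On the shock, $y\le-0.05$ in case A and $y\le0$ in case B. So $y\le\frac14(e^{R-0.2}-1)_+$ in case A, and $y\le\frac14(e^R-1)$ in case B.

On the line $m=1$, $R$ increases with $t$ because $x+y>0$. Integrating the bounds on $y$ along the part of this line in $\mathcal D$ gives
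$$\int_{R\le R_0}\frac{y_\pm}{x+y}\,dR\le I_\pm . \tag{9}$$

*Step 2: the compressive band.* Call *the band* the part of $\mathcal D\cap\{m\le1\}$ covered by the backward characteristics that leave $m=1$ with $R\le R_0$. It adjoins $mt=1$. For $m<1$ we have $E=0$, so $y$ keeps its sign along backward characteristics. Hence $y\ge0$ in the rest of $\mathcal D\cap\{m\le1\}$.

For $m\le1$ write $e^{-hR}=c/c_0=r_1+r_2$, where $r_1,r_2$ are the Riemann invariants normalized by
$$D_+r_1=0,\qquad D_-r_2=0,\qquad r_2=0\ \text{ on }mt=1.$$
By the choice of $\Gamma$, $r_1\ge(1-\sigma)/2$. Also $D_+r_2=-hye^{-hR}$, so on $m=1$
$$\frac{dr_2}{dR}=-he^{-hR}\frac y{x+y}.$$
By (9), the total decrease of $r_2$ across the band is at most $hI_+$, and its total increase is at most $hI_-$. Therefore
$$e^{-hR}\ge\tfrac{1-\sigma}2-hI_+\ge\zeta$$
in the band. Along each forward characteristic there, $\int y_\pm\,dz\le I_\pm/\zeta$.

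Since $D_+\log x=1-x+\theta y$ and $x=1$ initially,
$$-\theta I_-/\zeta\le\log x\le\theta I_+/\zeta .$$
So $x_*<x<6/5$ in the band. The bound $e^{-hR}\ge\zeta$ also gives $R\le3.63$ in case A and $R\le2.9$ in case B.

On a backward characteristic in the band with $y<0$, put $Y=-1/y$. It starts from $Y\ge1/y_*$ and satisfies
$$\frac{dY}{dR}=\frac{Y-1}x-\theta Y.$$
For $Y\ge1$ the right side is at least $-\frac56-(\theta-\frac56)Y$. So $Y>1$ until $R$ has increased by $3.2$. This settles case B. In case A, the right side is at least $-4/3$ for $0<Y\le1$. Hence $Y\ge1-\frac43(0.43)>\frac13$, and $y\ge-3$.

*Step 3.* A first contact $x=x_*$ must occur outside the band. There $y\ge-y_*$, so
$$D_+x\ge x_*(1-x_*-\theta y_*)>0,$$
a contradiction. ∎

**Proof of (a) and (c).** Lemmas 2–4 give $|x|,|y|\le3e^{hR}$ and $0\le\omega\le1$. Also
$$C=e^{-\psi/k-2R}\le e^{-2R},\qquad \ell\ge m\ge1/t .$$
Since $h<2$, we get $|\varphi_t|=C|x+y|/(2\ell)\le3t$. On $mt=1$ we have $\varphi=\log t$. On the shock, $0\le d\varphi/dt=\omega\dot M/\ell\le1$.

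So $\varphi$ and $\psi$ are bounded on bounded time intervals, and therefore so are $R$, $x$, $y$ and $K'$. The state stays in a compact subset of $\{p,v>0\}$, and its first derivatives stay bounded.

Finally, by (6), the function $r=u+2c/(\gamma-1)$ satisfies
$$D_+r=-\frac{4cE}{\gamma-1}\le0. \tag{10}$$
Thus $r\le0$ on $\Gamma$. On the shock, $r$ has a positive lower bound on bounded time intervals. The gradient bound therefore keeps $\Gamma$ away from the shock, and the local solution continues for all time. ∎

## 4. The limiting profile

A *profile* is a constant $\bar\omega$, with $\bar E=\epsilon\bar\omega$, together with smooth functions $\bar x,\bar y$ of $R\ge0$ such that
$$(\bar y-\bar\omega)\bar x'=\bar F,\qquad(\bar x+\bar\omega)\bar y'=\bar G,\qquad \bar y_0=\lambda\bar x_0,\qquad\bar\omega=\chi\bar x_0. \tag{11}$$
The subscript $0$ denotes the value at $R=0$. The sonic line is $\bar y=\bar\omega$.

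In case A, substitution verifies the explicit profile
$$\bar\omega=\tfrac34,\qquad \bar x=\Theta+\tfrac9{16},\qquad\bar y=\Theta-\tfrac9{16},\qquad\Theta=\tfrac{3\sqrt7}{16}e^{R/3}. \tag{12}$$

**Lemma 5.** For $\gamma\ge5/3$ there is a profile with
$$0\le\bar x'\le h\bar x,\qquad\bar y'>0,\qquad \bar y<\bar x\le1+h\bar\omega+\theta\bar y_+ .$$
For $\gamma\ge2$ it satisfies $\chi/(1-\lambda)\le\bar\omega\le k$. In case B it satisfies $0.94\chi\le\bar\omega\le1.5\chi$.

*Proof.* Fix $\omega$ in the stated interval and consider $y\ge-y_*$. Let $N_0(y)$ be the larger root in $x$ of $F$, and let $N_1(y)$ be the larger root of
$$F_1=F-hx(y-\omega)=x(1+h\omega+y-x)-Ey.$$
For $y\ge0$, both quadratics are nonnegative at $x=1+y$. Thus
$$1+y\le N_0\le1+\theta y,\qquad 1+y\le N_1\le1+h\omega+y.$$
For $y<0$, which occurs only in case B,
$$0.94<1+\theta y\le N_0<N_1\le1+h\omega.$$
The two curves cross only at $y=\omega$. Implicit differentiation gives
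$$N_0'=\frac{\theta x-E}{x-Ey/x}>0,\qquad N_1'=\frac{x-E}{x-Ey/x}\in(0,1).$$

Let $\mathcal W$ be the closed region between the curves. In $\mathcal W$ we have $0\le F/(y-\omega)\le hx$ for $y\neq\omega$. We also have $G>0$ there. For $y\ge0$ this follows from $x\ge1+y$, and for $y<0$ from $G\ge x(E+\theta y)$.

On $x=N_1$ we have $G<hx(x+\omega)$. For $y<0$ this follows from $G\le Ex$ and $\epsilon<h$. For $y\ge0$, put $d=x-y\in[1,1+h]$. Then
$$hx(x+\omega)-G=hd^2+y\big(1-(1-h)d\big)+(h-\epsilon)\omega x>0.$$

Consider the planar system
$$\dot x=(x+\omega)F,\qquad\dot y=(y-\omega)G.$$
In $\mathcal W$, its orbits move away from $y=\omega$. Their slope $dx/dy$ is $0<N_0'$ on $x=N_0$, and it exceeds $1>N_1'$ on $x=N_1$. So they cannot leave $\mathcal W$ through either curve.

The crossing point is a hyperbolic saddle, with eigenvalues $(x+\omega)F_x<0$ and $G>0$. Its stable manifold lies in $y=\omega$. Orbits that start in $\mathcal W$ arbitrarily near the saddle accumulate on the two unstable branches, so these branches lie in $\mathcal W$. They form a smooth graph $x=\Xi_\omega(y)$ over $y\ge-y_*$, which depends continuously on $\omega$.

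It remains to solve $\Xi_\omega(\lambda\omega/\chi)=\omega/\chi$.

- For $\gamma\ge2$, the bound $\Xi_\omega\ge1+y$ gives "$\ge$" at $\omega=\chi/(1-\lambda)$. Since $\lambda\omega/\chi<\omega$, the bound $\Xi_\omega\le N_1$ and (3) give "$\le$" at $\omega=k$.
- In case B, the bounds $0.94<\Xi_\omega\le1+h\omega$ and $h\chi<1/3$ give the same inequalities at the two endpoints.

The intermediate value theorem provides $\bar\omega$. Parametrize the graph by $\bar y'=\bar G/(\bar x+\bar\omega)$, starting from $\bar y_0=\lambda\bar\omega/\chi$. This solution exists for all $R\ge0$, because $\bar y'\le\theta\bar y+\bar E$ when $\bar y\ge0$. ∎

## 5. Contraction to the profile

We work in $\mathcal D^+=\mathcal D\cap\{m\ge1\}$, and evaluate $\bar x,\bar y$ at the value $R(m,t)$ of the actual solution. Put $\delta=2y_*$ and $b=\bar y+\delta$, and define
$$U=\frac{\bar x}x-1,\qquad Q=\frac b{y+\delta},\qquad V=Q-1,\qquad Z=\frac{\bar\omega}\omega-1.$$
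On the shock, $Z=U$ and $V=\lambda xU/(\lambda x+\delta)$. Hence
$$|V|\le|U|=|Z|\qquad\text{on the shock}. \tag{13}$$

For $\gamma=2$, both $y$ and $\bar y$ vanish on the shock. In that case $y/R$ is the mean of $G/(x+\omega)$ along a backward characteristic, and it tends to $\epsilon\chi x/(1+\chi)$ at the shock. So $V$ extends continuously with $V=U$, and (13) still holds. For $\gamma\ge2$ we have $y>0$ off the shock in $\mathcal D^+$, because the source $Ex$ is positive.

Define
$$\alpha=\frac{\bar x'}{\bar x},\qquad a=\theta-\alpha-\frac{\bar E}{\bar x},\qquad H=\frac{\theta b-\bar y'+(E-\theta\delta)Q}b,$$
$$g=1-2\delta+\frac\delta b\big[\theta\bar x-(1-\delta)(1+Q)\big].$$
Note that $0\le\alpha\le h$ and $0<a\le\theta$. From (4),
$$D_+U=(1+U)\big[\alpha(y-\omega)-F/x\big],$$
$$D_-V=Q\Big[\frac{\omega\bar y'}b+\frac{y(1+y)}{y+\delta}-xH\Big]. \tag{14}$$
By (11), both right sides vanish at $(x,y,\omega)=(\bar x,\bar y,\bar\omega)$. Subtracting these zero values gives the exact identities
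$$D_+U=(\delta a-1)U+\omega\Big(\frac{\epsilon y}x-\alpha\Big)(U-Z)+a(y+\delta)(V-U), \tag{15}$$
$$D_-V=gV+\omega\,\frac{\bar y'-\epsilon\bar x}b\,(V-Z)+xH(U-V). \tag{16}$$

**Choice of exponents.** Take $\kappa=\mu=3/4$ in case A. Take $\kappa=0.95$ and $\mu=0.85$ in case B.

For $\gamma\ge2$, take $(\kappa,\mu)$ close to $(1/k,1)$ such that $\kappa>\max(1,h)$, $\kappa k<\mu<1$ and
$$1+k(\theta-\tau)(1+\tau^{\kappa/h})<\kappa+\mu\qquad(0\le\tau\le1). \tag{17}$$
To see that this is possible, note that at $\kappa=1/k>h$,
$$(\theta-\tau)(1+\tau^{\kappa/h})\le(\theta-\tau)(1+\tau)\le k^{-2}.$$
The first inequality is strict for $0<\tau<1$. The second is strict unless $\tau=h/2$. So (17) holds at $(1/k,1)$, and by compactness it holds nearby.

In all cases $\kappa\ge h$ and $\nu:=\mu-\kappa\Omega\in(0,1)$.

**Lemma 6.** Put $B=\omega(1+e^{-\kappa R})(\bar y'-\epsilon\bar x)_+/b$. In $\mathcal D^+$:

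1. $\delta a-1+(1+e^{-\kappa R})Ey_+/x<\kappa y-\mu$.

Off the shock, also:

2. If $Q<1$, then $\omega\bar y'/b+y(1+y)/(y+\delta)\ge0$.
3. If $Q\ge Q_0:=\max(1,\bar\omega/\omega)$, then $H\ge0$.
4. If $X\ge\max(x_*,\bar x/Q)$, then $g+B<\mu+\kappa X$.

We first use the lemma and then prove it.

**Proposition 7.** There is $N$ such that $|U|,|V|\le Ne^{\kappa R-\nu z}$ in $\mathcal D^+$.

*Proof.* Let $w=Ne^{\kappa\varphi-\mu z}$. Then
$$D_+w=(\kappa y-\mu)w,\qquad D_-w=(\kappa x+\mu)w.$$
Since $\psi\le\Omega z$, we have $w\le Ne^{\kappa R-\nu z}$.

On $m=1$ we have $w=Ne^{\kappa R}$, $x\ge x_*$ and $\bar x\le\bar x_0e^{hR}$. So $|U|<w$ on this whole line if $N$ is large. By (13), also $|V|<w$ at $O$.

Suppose that $\max(|U|,|V|)$ reaches $w$, and take a point where this first happens. The quantity $Z$ is constant on particle paths, and the value of $w$ where the path meets the shock is $we^{-\kappa R}$. So (13) gives $|Z|\le we^{-\kappa R}$. There are three cases.

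*The case $|U|=w$.* The point is not on $m=1$. So a forward characteristic arrives from within $\mathcal D^+$, and $D_+(|U|-w)\ge0$. With $s=\operatorname{sgn}U$,
$$0\le s(U-Z)\le(1+e^{-\kappa R})w,\qquad s(V-U)\le0.$$
Then (15) and Lemma 6(1) give $D_+(|U|-w)<0$, a contradiction.

In the other two cases $|U|<|V|=w$. By (13) the point is off the shock, so $D_-(|V|-w)\ge0$.

*The case $V=w$.* Then $Q\ge Q_0$ and $x\ge\bar x/Q$. By (16) and Lemma 6(3, 4),
$$D_-V\le(g+B)w<D_-w,$$
a contradiction.

*The case $V=-w$.* Then $x_*\le x\le X:=\bar x/Q$. By (14), $D_-(-V-w)$ is an affine function of $x$ when $R,y,\omega,w$ are held fixed. It is negative at $x=0$ by Lemma 6(2). At $x=X$ we have $U=V$, so (16) bounds it by $(g+B-\mu-\kappa X)w<0$. It is therefore negative at the actual value of $x$, a contradiction. ∎

**Proof of Lemma 6.** From (11),
$$\bar y'-\epsilon\bar x=\frac{\bar y(\theta\bar x-1-\bar y)-\epsilon\bar x^2}{\bar x+\bar\omega},\qquad P:=\theta\bar y+\bar E-\bar y'=\frac{\epsilon\bar\omega^2+\bar y(1+\theta\bar\omega+\bar y)}{\bar x+\bar\omega}. \tag{18}$$
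In every case $E>\theta\delta$ and $EQ_0\ge\bar E$. So for $Q\ge Q_0$,
$$bH\ge P-\theta\delta(Q_0-1). \tag{19}$$

***The case $\gamma\ge2$.*** Here $\delta=0$, $g=1$, $x\ge1$ and $y,\bar y\ge0$. Part (1) follows from $2E<1<\kappa$ and $\mu<1$. Part (2) is immediate. Part (3) follows from (18) and (19).

By (3) and $\bar\omega\le k$, we have $\bar x_0\le1+\bar y_0+h\bar\omega$. Hence
$$\frac{\bar y'-\epsilon\bar x}{\bar y}\le h+\frac{\bar x-1-\bar y-h\bar\omega}{\bar x+\bar\omega}\le h+\frac{\bar x-\bar x_0}{\bar x}\le\theta-e^{-hR}.$$
Part (4) now follows from (17) with $\tau=e^{-hR}$.

***Part (2) in cases A and B.*** Only $y<0$ needs attention. Then $\bar y<y<0$, so $y(1+y)/(y+\delta)\ge\bar y/b$. Inequality (8) applies to the profile and gives $\bar y'\ge\beta$. Finally $\beta\omega>|\bar y_0|$, because $0.078>0.067$ in case A and $0.042>0.032$ in case B.

***Case A.*** By (12),
$$a=1-\frac1{8\bar x}<1,\qquad b>\frac1{10},\qquad B=0,\qquad g=\frac89+\frac{8-15Q}{108\,b}.$$

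(1) For $-\frac1{12}\le y\le0$, the claim follows from $-\frac56<-\frac{13}{16}$. For $y>0$, use $E/x\le\frac12$ and the bound $e^{-\kappa R}\le e^{-R/3}\le L/(L+y)$ from Lemma 2. They give
$$(1+e^{-\kappa R})\frac{Ey}x-\kappa y\le\frac{y(L-y)}{4(L+y)}\le\frac L{16}<\frac1{12}=1-\delta-\mu.$$

(3) We have $P=\Theta-\frac7{16}>0.058$, while $\theta\delta(Q_0-1)\le\frac29\big(\frac{0.75}{0.602}-1\big)<0.055$.

(4) If $Q\ge8/15$, then $g\le8/9<\mu+\kappa x_*$. Otherwise $X>15/8$, and $g<1.63<\mu+\kappa X$.

***Case B.*** Here $\delta=0.064$ and $\theta\delta<0.107$.

(1) This follows from $2E/x<0.7<\kappa$ and $-0.893<-\mu-\kappa y_*$.

(3) Put $f=\epsilon\bar\omega^2/(1+\theta\bar\omega)$. Since $\bar\omega\ge\bar x_0/2$ and $0.94\,Q_0\le\bar x_0\le1.5$,
$$f\ge\frac{\bar x_0^2}{12+10\bar x_0}\ge0.08\,\bar x_0-0.037\ge0.0752\,Q_0-0.037>y_*.$$
Lemma 5 gives $\bar x+\bar\omega\le1+\theta\bar\omega+\theta\bar y_+$. So (18) yields $P\ge f+\min(\bar y,0)$. Also
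$$\bar y=Q(y+\delta)-\delta\ge0.032(Q_0-2),$$
and $Q_0<2$. By (19),
$$bH\ge0.0752\,Q_0-0.037+0.032(Q_0-2)-0.107(Q_0-1)>0.$$

(4) If $\bar y\le0$, then $B=0$ by (18). If $\bar y>0$, use $\bar y^2+\epsilon\bar x^2\ge2\sqrt\epsilon\,\bar x\bar y$, together with $\theta-2\sqrt\epsilon<0.512$ and $e^{-\kappa R}\le\bar x_0/\bar x$. They give
$$B\le0.876\,\Big(0.512-\frac1{\bar x}\Big)_+\Big(1+\frac{1.5}{\bar x}\Big)\le0.876\cdot0.512<0.45.$$

Put $\rho=\delta/b\in(0,2]$, so that $\rho\bar y_+=\delta(1-\rho)_+$. Using $Q\ge\bar x/X$ and $\bar x\le1.5+\frac53\bar y_+$,
$$g\le0.872+0.178(1-\rho)_++\rho\Big(1.564-\frac{1.404}X\Big).$$
This bound is affine in $\rho$ on $[0,1]$ and on $[1,2]$, and $B=0$ for $\rho\ge1$. So it suffices to check $\rho=0$ and $\rho=1$ with $B=0.45$, and $\rho=2$ with $B=0$. The three required inequalities are
$$0.65<0.95X,\qquad 2.036<0.95X+\frac{1.404}X,\qquad 3.15<0.95X+\frac{2.808}X.$$
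The first holds because $X\ge0.94$. By the arithmetic–geometric mean inequality, the other two right sides exceed $2.30$ and $3.26$. ∎

## 6. Proof of (d)

**The shock.** Proposition 7 and (13) give $\omega=\bar\omega+O(e^{-\nu z})$. Hence
$$\psi=\bar\omega z+\text{const}+O(e^{-\nu z}).$$
Let $t_s(z)$ be the time at which the shock reaches the particle $z$. Since $\dot M=\sigma e^{-\psi/k}$,
$$\frac{dm}{dz}=e^{z+\epsilon\psi},\qquad\frac{dt_s}{dz}=\sigma^{-1}e^{z+(\epsilon+1/k)\psi}.$$
In particular, $z\to\infty$ along the shock as $t\to\infty$.

Put $a_1=1+\bar E$ and $a_2=a_1+\bar\omega/k$. Integration gives constants $A_1,A_2>0$ with
$$m=A_1e^{a_1z}\big(1+O(e^{-\nu z})\big),\qquad t_s=A_2e^{a_2z}\big(1+O(e^{-\nu z})\big).$$
This proves the formulas for $M$ and $\dot M$, with
$$n=\frac{a_1}{a_2}=\frac{1+\epsilon\bar\omega}{1+\epsilon\bar\omega+\bar\omega/k},\qquad\varrho=\frac\nu{a_2}.$$

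The inequality $n>1/2$ is equivalent to $(2-3\epsilon)\bar\omega<1$. It holds because either $\bar\omega\le k$, or $\epsilon>1/3$ and $\bar\omega<1$. By (3), the inequality $n<2/3$ is equivalent to $(1-\lambda)\bar x_0+\bar E>1$. This follows from Lemma 5 or (12).

**The flow behind the shock.** Let $u_s,p_s$ be the values of $u,p$ for a given particle at time $t_s$. Along its path $R$ increases, since $x+y\ge x_*-y_*>0$. By the definitions, (4) and (6),
$$v=v_se^{4\epsilon R},\qquad p=p_se^{-2R/k},$$
$$\frac{d}{dR}\frac t{t_s}=2\sigma\,\frac{d\log t_s}{dz}\,\frac{e^{2R}}{x+y},\qquad \frac d{dR}\frac u{u_s}=\frac h\sigma\,e^{-hR}\,\frac{y-x}{x+y}. \tag{20}$$

Fix $R_1$. For $\gamma<2$ we must check that, for large $m$, the path stays in $\mathcal D$ until $R=R_1$. While $R\le R_1$, (20) gives $|r|=O(u_s)$, and $u_s\to0$ as $m\to\infty$. By (10), $r$ is at most a negative constant on $\Gamma\cap\{m\ge2\}$. So the path does not meet $\Gamma$ in this range.

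By Proposition 7, $(x,y)=(\bar x,\bar y)+O(e^{-\nu z})$ for $R\le R_1$. Also $d\log t_s/dz=a_2+O(e^{-\nu z})$. So $t/t_s$ and $u/u_s$ converge at this rate to smooth functions of $R$. The limit of $t/t_s$ is
$$\mathsf T(R)=1+2\sigma a_2\int_0^R\frac{e^{2R'}}{\bar x+\bar y}\,dR'.$$
It has positive derivative. It tends to infinity, because $\bar x+\bar y\le2\bar x_0e^{hR}$ and $h<2$.

Up to relative errors $O(t^{-\varrho})$,
$$\frac m{M(t)}=\Big(\frac t{t_s}\Big)^{-n},\qquad\frac{\dot M(t_s)}{\dot M(t)}=\Big(\frac t{t_s}\Big)^{1-n}.$$
Since $R_1$ is arbitrary, this proves the convergence in (d). The limit is smooth and is parametrized by $\xi=\mathsf T(R)^{-n}\in(0,1]$.

The rescaled flows $(v,\Lambda^{1-n}u,\Lambda^{2-2n}p)(\Lambda^nm,\Lambda t)$ solve (1)–(2) and converge locally uniformly as $\Lambda\to\infty$. Hence the limit is a self-similar solution. Its pressure profile is
$$\mathsf p=2\epsilon\,\mathsf T^{2-2n}e^{-2R/k}.$$
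This tends to $0$ as $\xi\to0$, because $\mathsf T=O(e^{2R})$ and $2-2n<1<1/k$.

For $\gamma=7/5$, (12) gives $a_1=21/16$, $a_2=35/16$, $\mathsf T=e^{5R/3}$ and $\xi=e^{-R}$. Thus $n=3/5$, and integrating (20) gives the stated profile. ∎

## References

1. C. F. von Weizsäcker, Genäherte Darstellung starker instationärer Stoßwellen durch Homologie-Lösungen, *Z. Naturforsch.* 9a (1954).
2. W. Häfele, Zur analytischen Behandlung ebener, starker, instationärer Stoßwellen, *Z. Naturforsch.* 10a (1955).
3. Ya. B. Zel'dovich, Motion of a gas under the action of a short-duration pressure (in Russian), *Akust. Zh.* 2 (1956).
4. Ya. B. Zel'dovich and Yu. P. Raizer, *Physics of Shock Waves and High-Temperature Hydrodynamic Phenomena*, Academic Press, 1966–67.
5. G. I. Barenblatt, *Scaling, Self-Similarity, and Intermediate Asymptotics*, Cambridge University Press, 1996.
6. S. Chakraborti, A. Dhar and P. L. Krapivsky, A splash in a one-dimensional cold gas, *SciPost Phys.* 13 (2022), 074.
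7. A. Kumar and R. Rajesh, Splash in an inhomogeneous gas in one dimension: exact analysis and molecular dynamics simulations, arXiv:2504.03549.
8. T.-T. Li, *Global Classical Solutions for Quasilinear Hyperbolic Systems*, Masson/Wiley, 1994.
9. D. Hu, Q. Li and Y. Zhang, On the one-dimensional piston model with large velocity variations, arXiv:2508.13971.
10. G. Cialdea, Nonlinear stability of the Guderley imploding shock wave in radial symmetry, arXiv:2610.01690.
11. G. Chen, G.-Q. Chen and S. Zhu, Formation of singularities and existence of global continuous solutions for the compressible Euler equations, arXiv:1905.07758.
12. G. Chen, F. El-Katri and Y. Hu, Existence and singularity formation for the supersonic expanding wave of radially symmetric non-isentropic compressible Euler equations, arXiv:2603.09199.
13. G. Lai, Global non-isentropic rotational supersonic flows in a semi-infinite divergent duct, arXiv:1907.05221.
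14. J. Li, T. Zhang and Y. Zheng, Simple waves and a characteristic decomposition of the two dimensional compressible Euler equations, *Comm. Math. Phys.* 267 (2006).
15. P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, *J. Math. Phys.* 5 (1964).
16. G. Chen, Formation of singularity and smooth wave propagation for the non-isentropic compressible Euler equations, *J. Hyperbolic Differ. Equ.* 8 (2011).
17. T.-T. Li and W.-C. Yu, *Boundary Value Problems for Quasilinear Hyperbolic Systems*, Duke University Mathematics Series V, 1985.
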